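\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\RC}{\mathcal{R}}
\newcommand{\PC}{\mathcal{P}}
\newcommand{\KC}{\mathcal{K}}
\newcommand{\GC}{\mathcal{G}}
\newcommand{\IC}{\mathcal{I}}
\newcommand{\JC}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\width}{width}

\title{On $\Delta$-Modular Integer Linear Problems And Their Relaxations With Few Integer Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

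\begin{document}
\maketitle

\begin{abstract}
We study the problem $\max\{c^\top x \colon b_l \le Ax \le b_r,\ x \in \ZZ^n\}$, where $A$ is an integer matrix of rank $n$ with $n+m$ rows, whose $n\times n$ minors are at most $\Delta$ in absolute value. The known algorithms that are polynomial in $\Delta$ are exponential in $m$, and the problem is NP-hard already for $\Delta \le n^2$.

We show that this obstacle disappears if the constraints may be violated by an additive term $\rho = O(\log(\min\{n,m\}+2) + \log^2(2\Delta))$. For every such $A$, there are $O(\log\Delta/\log\log\Delta)$ integer linear forms with the following property: any point at which these forms are integer can be rounded to $\ZZ^n$ with error at most $\rho$ in each row and without loss in the objective. This number of forms is optimal. As a consequence, we obtain a randomized algorithm, polynomial in the input size and in $\Delta$ for all $n$ and $m$, which either proves infeasibility or finds an integer point that is at least as good as the optimum and violates no constraint by more than $\rho$.

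We also obtain an exact flatness theorem that is independent of $n$ and polylogarithmic in $\Delta$. In particular, a lattice-free $\Delta$-modular simplex has width $O(\log^3(2\Delta))$, while the previous bounds were linear in $\Delta$.
\end{abstract}

\section{Introduction}

\subsection{Basic Definitions And Notations}

For a matrix $A$, we write $A_i$ for its $i$-th row, $A_{\IC}$ for the sub-matrix formed by the rows in $\IC$, and $A_{\IC\JC}$ for the sub-matrix with rows $\IC$ and columns $\JC$. The unit vectors are $e_j$, and $\one$ is the all-one vector. Floors, ceilings and inequalities are applied to vectors coordinate-wise. The symbol $\log$ means $\log_2$, and $\varphi$ is the encoding length of the input.

\begin{definition}
Let $A \in \ZZ^{(n+m)\times n}$ have rank $n$. A \emph{base} is a set $\BC$ of $n$ row indices with $\det A_{\BC} \ne 0$. We put $\Delta = \Delta(A) = \max_{\BC}|\det A_{\BC}|$, and call $A$ \emph{$\Delta$-modular}.
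\end{definition}

\begin{definition}
The \emph{width} of a nonempty polyhedron $\PC \subseteq \RR^n$ in a direction $u$ is $\sup\{u^\top(x-x') \colon x,x' \in \PC\}$. The \emph{lattice width} $\width(\PC)$ is the infimum of this value over $u \in \ZZ^n\setminus\{0\}$. We call $\PC$ \emph{lattice-free} if $\PC\cap\ZZ^n=\emptyset$.
\end{definition}

Throughout the paper,
\begin{equation}\label{rho_eq}
\rho = \Bigl\lceil c_0\cdot\bigl(\log(\min\{n,m\}+2) + \log^2(2\Delta)\bigr)\Bigr\rceil,
\end{equation}
where $c_0$ is the absolute constant that comes from the proof of Lemma \ref{round_lm}.

\subsection{Known Facts On Lattices And Convex Sets}

We use four known results.

\begin{fact}\label{KZ_fact}
Every lattice $\Lambda\subseteq\ZZ^s$ of rank $s$ has a Korkine--Zolotarev basis $b_1,\dots,b_s$. This means that each Gram--Schmidt vector $b_i^*$ is a shortest nonzero vector in the projection of $\Lambda$ orthogonally to $b_1,\dots,b_{i-1}$. Such a basis can be found in time $2^{O(s)}\cdot\poly(\varphi)$ by $s$ calls to the shortest vector algorithm of \cite{MV}. By Minkowski's theorem, a lattice $\Gamma$ of rank $k$ has a nonzero vector of length at most $\sqrt{k}\cdot(\det\Gamma)^{1/k}$.
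\end{fact}

\begin{fact}[\cite{DPV,DadushDis}]\label{IP_fact}
Let a compact convex set $\KC\subseteq\RR^k$ be given by a strong separation oracle and by a ball that contains it. Then one can find a point of $\KC\cap\ZZ^k$, or correctly report that there is none, in expected time $k^{O(k)}$ times a polynomial in the lengths of the input and of the oracle answers.
\end{fact}

\begin{fact}[\cite{RR}]\label{flat_fact}
A nonempty lattice-free rational polyhedron in $\RR^k$, $k \ge 1$, has lattice width $O(k\log^3(2k))$.
\end{fact}

The result of \cite{RR} is stated for convex bodies. A rational polyhedron without interior has lattice width $0$. An unbounded one with interior is handled by intersecting it with growing balls, since only finitely many directions can be flat for the first of these intersections.

\begin{fact}[\cite{LPSX}]\label{rows_fact}
A $\Delta$-modular matrix of rank $n$ has at most $(n^2+n)\Delta^2+1$ distinct rows.
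\end{fact}

\subsection{The Problem Under Consideration And The Motivation}

Following \cite{GSMP}, we work with the bounded problem in the canonical form.

\begin{definition}
Let $A\in\ZZ^{(n+m)\times n}$ have rank $n$, $c\in\ZZ^n$, $b_l\in(\ZZ\cup\{-\infty\})^{n+m}$, and $b_r\in(\ZZ\cup\{+\infty\})^{n+m}$. The problem is
\begin{gather}
c^\top x\to\max\notag\\
\begin{cases}
b_l\le Ax\le b_r\\
x\in\ZZ^n.
\end{cases}\label{CF}\tag{BILP-CF}
\end{gather}
A point $z\in\ZZ^n$ is \emph{$\rho$-feasible} if $b_l-\rho\one\le Az\le b_r+\rho\one$.
\end{definition}

The central question of the area is Shevchenko's conjecture \cite{Shevchenko}, which says that \ref{CF} is polynomial-time solvable for each fixed $\Delta$. It holds for $\Delta\le2$ \cite{AWZ} and for some structured matrices, see \cite{FJWY,Fiorini26}. It is open for $\Delta\ge3$.

D.~Gribanov, I.~Shumilov, D.~Malyshev, and P.~Pardalos \cite{GSMP} raise a related question: when can the dependence on $\Delta$ be polynomial? Their answer is to fix $m$. For one-sided constraints they obtain the bound $f(m)\cdot\Delta^2$, and for two-sided constraints the bound $f(m)\cdot n\cdot\Delta^{m+1}$, up to logarithmic factors and the cost of linear programming. The first bound was improved in \cite{CGMP} to
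$$
O(\log m)^{2m}\cdot\Delta^2+2^{O(m)}\cdot\poly(\varphi),
$$
see also \cite{Komlos26}. For bounded variables, with the largest entry of the matrix as the parameter, an exponent linear in $m$ was recently reached in \cite{CMZ}. All these bounds are exponential in $m$. No exact algorithm can be polynomial in both $\varphi$ and $\Delta$, unless $\mathrm{P}=\mathrm{NP}$ (see Remark \ref{hard_rm}).

For large $m$, the available general tool is to round a solution of the LP relaxation. Rounding errors are controlled by proximity and slack bounds \cite{CGST,CKPW,GMP}. The best bound known to us says that a slack of order $\Delta+O(\log m)$ guarantees an integer solution \cite{GMP}. The linear term cannot be avoided by rounding alone: for $A=(\Delta)$ and $x=1/2$, every integer $z$ has $|A(z-x)|\ge\Delta/2$.

The same linear dependence occurs in flatness theorems. A lattice-free $\Delta$-modular polyhedron has width $O(n\Delta)$ \cite{CKPW}. For simplices, the width is at most $\Delta$ \cite{GV}, and even less than $\lfloor\Delta/2\rfloor$ \cite{HKW}.

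Our aim is to replace $\Delta$ by a power of $\log\Delta$ in these rounding and flatness statements. The main step is to show that all large rounding errors are caused by a few integer linear forms, which can be found efficiently.

\subsection{Normalization With Respect To A Base}\label{norm_subs}

Fix a base $\BC$. After renumbering the rows, $\BC=\{1,\dots,n\}$. Let $\NC$ be the set of the other $m$ rows, and put
$$
D=|\det A_{\BC}|\le\Delta,\qquad T=AA_{\BC}^{-1},\qquad y=A_{\BC}\,x.
$$
Then $Ax=Ty$, and $T_{\BC}$ is the identity matrix. For $\IC\subseteq\NC$ and $\JC\subseteq\BC$ of equal size,
\begin{equation}\label{swap_eq}
\bigl|\det A_{(\BC\setminus\JC)\cup\IC}\bigr|=D\cdot|\det T_{\IC\JC}|.
\end{equation}

\begin{definition}
A square sub-matrix is \emph{improving} if its determinant exceeds $2$ in absolute value. The base $\BC$ is \emph{reduced} if all entries of $T$ are at most $2$ in absolute value.
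\end{definition}

\begin{remark}\label{swap_rm}
By \eqref{swap_eq}, an improving sub-matrix of $T_{\NC}$ gives a new base whose determinant is more than twice as large. So at most $\log\Delta$ such exchanges can be made in total. In particular, a reduced base can be found in polynomial time. A base with $D=\Delta$ is reduced and has no improving sub-matrices.
\end{remark}

\section{Description Of The Results And Related Papers}

The paper has two parts. The first one contains the rounding theorem and the algorithms. The second one is about the lattice width.

\subsection{Results Of The First Part}

\begin{enumerate}
\item For every $\Delta$-modular matrix $A$, there is an integer matrix $W$ with $k$ rows, where $k^k\le\Delta^2$, with the following property. If $Wx\in\ZZ^k$, then for every $c$ there is $z\in\ZZ^n$ such that
$$
c^\top z\ge c^\top x\qquad\text{and}\qquad\|A(z-x)\|_\infty\le\rho.
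$$
Thus $k=O(\log\Delta/\log\log\Delta)$, whatever $n$ and $m$ are, and this order is optimal. See Theorem \ref{round_th} and Remark \ref{k_rm}.

\item There is a randomized algorithm with the expected complexity bound
$$
\poly(\varphi,\Delta),
$$
which either proves that \ref{CF} is infeasible or returns a $\rho$-feasible point whose value is at least the optimum. Its answer is always correct, and at most $m+\log\Delta$ rows are violated. The degree of the polynomial does not depend on $m$. See Theorem \ref{alg_th}.

For example, let $\Delta$ be polynomial in $n$, which is a range where the problem is NP-hard. Then the running time is polynomial and the violation is $O(\log^2n)$. Neither the violation nor the dependence on $\Delta$ can be dropped, see Remark \ref{hard_rm}.

\item The same complexity bound holds for the standard form with upper bounds, with all equations satisfied exactly. It also holds for the $l_\infty$ closest vector problem with additive error $\rho$. Moreover, for every $b$, feasibility of $Ax\le b+t\one$ is decided exactly for all integers $t$ with at most $2\rho$ exceptions. See Subsection \ref{cor_subs}.
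\end{enumerate}

\subsection{Results Of The Second Part}

\begin{enumerate}
\item If $\PC=\{x\colon b_l\le Ax\le b_r\}$ is nonempty and lattice-free, then
$$
\width(\PC)=O\Bigl(\bigl(m+\log(2\Delta)\bigr)\cdot\bigl(\log(m+2)+\log^2(2\Delta)\bigr)\Bigr).
$$
For simplices, this is $O(\log^3(2\Delta))$, which improves the bounds of \cite{GV,HKW} exponentially. The lower bound is $\frac12\log\Delta-1$. See Theorem \ref{flat_th} and Corollary \ref{simplex_cor}.

\item For arbitrary $m$, moving all constraints of a lattice-free polyhedron inwards by $\rho$ leaves a set that is empty or has lattice width $O(\log(2\Delta)\cdot(\log\log(4\Delta))^2)$. See Theorem \ref{flat_th}.
\end{enumerate}

These results do not settle Shevchenko's conjecture, because our algorithm may violate constraints. They improve on plain rounding only when $\Delta$ is large compared to $\log\min\{n,m\}$. They also leave open the question from \cite{CKPW} whether the lattice width is bounded in terms of $\Delta$ alone for unrestricted $m$.

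\subsection{Other Related Papers}

J.~Paat, M.~Schl\"oter, and R.~Weismantel \cite{PSW} introduced the \emph{integrality number}, the least number of integer variables in an exact mixed-integer formulation. Their bounds are polynomial in $\Delta$. Theorem \ref{round_th} is an approximate counterpart with a sub-logarithmic number of variables.

Our proofs use several known ideas. The finite group attached to a base is due to R.~Gomory \cite{Gomory}. Passing to a base of nearly maximal determinant, so that discrepancy bounds apply to $T$, is the approach of \cite{CGMP,GMP}. The bound on discrepancy in terms of minors is due to H.~Jiang and V.~Reis \cite{JR}, following \cite{LSV,Matousek}. Lemma \ref{walk_lm} is a version of it that preserves given equations. We prove it by a random walk in the style of \cite{Bansal,LM}. Generating a group by a maximal dissociated set is a standard device of additive combinatorics \cite{TaoVu}, and the proof of Lemma \ref{W_lm} uses the nearest plane method \cite{Babai}.

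The new point is to replace Gomory's congruence by a few linear forms, to make these forms integer first, and to preserve them during the rounding.

\section{Rounding With A Few Integer Variables}

In this Section, $\BC$ is a fixed base, and we use the notation of Subsection \ref{norm_subs}.

\subsection{The Choice Of The Integer Variables}

An integer vector $y$ corresponds to an integer $x$ only if it satisfies a congruence. We first express this congruence through at most $\log D$ forms with small coefficients.

\begin{lemma}\label{C_lm}
In time $\poly(\varphi,D)$, one can find a set $\SC\subseteq\BC$ of size $s\le\log D$, a matrix $C\in\{0,\pm1\}^{\SC\times\BC}$ whose columns in $\SC$ form the identity matrix, and a basis of a lattice $\Lambda\subseteq\ZZ^{\SC}$ with $\det\Lambda=D$, such that
$$
A_{\BC}^{-1}y\in\ZZ^n\iff Cy\in\Lambda,\qquad\text{for all }y\in\ZZ^n.
$$
\end{lemma}

\begin{proof}
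The group $\GC=\ZZ^n/A_{\BC}\ZZ^n$ has order $D$. Let $g_j\in\GC$ be the class of $e_j$. Start with $\SC=\emptyset$, and maintain the set $\Sigma$ of all subset sums of $(g_i)_{i\in\SC}$. Scan $j=1,\dots,n$, and add $j$ to $\SC$ if $g_j\notin\Sigma-\Sigma$. In that case $\Sigma$ and $g_j+\Sigma$ are disjoint, so $|\Sigma|$ doubles. Hence $2^s\le D$.

At the end, every $g_j$ lies in $\Sigma-\Sigma$. So $g_j=\sum_{i\in\SC}C_{ij}\,g_i$ with $C_{ij}\in\{0,\pm1\}$. For $j\in\SC$, we take the trivial representation.

Let $\Lambda$ be the kernel of the homomorphism $\ZZ^{\SC}\to\GC$, $u\mapsto\sum_i u_ig_i$. This map is onto, so $\det\Lambda=D$. A basis of $\Lambda$ is obtained from a Hermite normal form. Finally, the class of $y\in\ZZ^n$ equals $\sum_jy_jg_j=\sum_{i\in\SC}(Cy)_i\,g_i$, and it is zero exactly when $Cy\in\Lambda$.
\end{proof}

We could impose the condition $Cy\in\Lambda$ directly, using $s$ integer variables. However, Fact \ref{IP_fact} would then cost $s^{O(s)}$, which is not polynomial in $D$. So we drop the directions in which $\Lambda$ is dense.

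\begin{lemma}\label{W_lm}
In time $\poly(\varphi,D)$, one can find a matrix $W\in\ZZ^{k\times n}$ of rank $k$, where $k\le s$ and $k^k\le D^2$, with the following property. If $Wx\in\ZZ^k$ and $\gamma\in\RR^n$, then there is a vector $t\in\RR^n$, supported on $\SC$, such that
$$
C(A_{\BC}x+t)\in\Lambda,\qquad\gamma^\top t\ge0,\qquad\|t\|_1\le s^2.
$$
For rational $x$ and $\gamma$, this vector can be found in polynomial time. The case $k=0$ is allowed, and then there is no condition on $x$.
\end{lemma}

\begin{proof}
Compute a Korkine--Zolotarev basis $b_1,\dots,b_s$ of $\Lambda$. By Fact \ref{KZ_fact}, this takes time $2^{O(s)}\poly(\varphi)=\poly(\varphi,D)$. Let $h\ge0$ be the largest index such that $\|b_i^*\|_2\le s$ for all $i\le h$, and put $k=s-h$.

Let $\beta(x)\in\RR^s$ be the coordinate vector of $CA_{\BC}x$ in the basis $b_1,\dots,b_s$. By Lemma \ref{C_lm}, $\beta$ maps $\ZZ^n$ into $\ZZ^s$. It has rank $s$, because $C$ does. Define $Wx=(\beta_{h+1}(x),\dots,\beta_s(x))$. Then $W$ is an integer matrix of rank $k$.

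Assume that $k\ge1$. Let $\Gamma$ be the projection of $\Lambda$ orthogonally to $b_1,\dots,b_h$. The Gram determinant of these $h$ integer vectors is at least $1$, so $\det\Gamma\le D$. A shortest nonzero vector of $\Gamma$ is $b_{h+1}^*$. Therefore,
$$
k\le s<\|b_{h+1}^*\|_2\le\sqrt k\cdot D^{1/k},
$$
which gives $k^k\le D^2$.

Now let $Wx\in\ZZ^k$, and put $w=CA_{\BC}x$. We process $i=h,h-1,\dots,1$. Adding $\tau b_i^*$ to $w$ changes its $i$-th coordinate in the basis by $\tau$, and it does not change the later coordinates. So there is $\tau_i\in(-1,1)$ that makes the $i$-th coordinate integer, and we can choose its sign so that $\tau_i\,\gamma_{\SC}^\top b_i^*\ge0$. Replace $w$ by $w+\tau_ib_i^*$. At the end, $w\in\Lambda$.

Let $t$ be equal to $\sum_{i\le h}\tau_ib_i^*$ on $\SC$ and to zero elsewhere. The columns of $C$ in $\SC$ form the identity matrix, so $C(A_{\BC}x+t)\in\Lambda$. By the choice of signs, $\gamma^\top t\ge0$. Finally, $\|t\|_1\le\sqrt s\,\|t\|_2\le\sqrt s\cdot\sqrt h\cdot s\le s^2$.
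\end{proof}

\subsection{Partial Rounding That Preserves Given Equations}

The next two lemmas hold for an arbitrary real matrix. Each of them either makes progress or finds an improving sub-matrix. For this reason, the algorithm never has to compute a base of maximal determinant. We write $\Pi_U$ for the orthogonal projection onto a subspace $U$.

\begin{lemma}\label{sub_lm}
Let $M$ be a real matrix with $p\ge1$ columns. Then $M$ has an improving sub-matrix, or there is a subspace $U\subseteq\RR^p$ with $\dim U>3p/4$ such that $\|\Pi_Ua\|_2\le7$ for every row $a$ of $M$. For rational $M$, one of these objects can be found in polynomial time.
\end{lemma}

\begin{proof}
Put $q=\lceil p/4\rceil$, and start with $U=\RR^p$. While some row $a$ has $\|\Pi_Ua\|_2>7$ and fewer than $q$ rows have been selected, select $a$ and replace $U$ by $U\cap a^\perp$. If fewer than $q$ rows are selected, then $\dim U\ge p-q+1>3p/4$, and we are done.

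Otherwise, the selected rows form a $q\times p$ matrix $H$. Their Gram--Schmidt vectors are longer than $7$, so $\det(HH^\top)>49^q$. Let $H'$ be any $q\times p'$ matrix with $p'>q$, and let $H'_{-j}$ be obtained from it by deleting the column $j$. The Cauchy--Binet formula gives
$$
\sum_j\det\bigl(H'_{-j}(H'_{-j})^\top\bigr)=(p'-q)\det\bigl(H'(H')^\top\bigr).
$$
So we can delete a column and keep at least the fraction $(p'-q)/p'$ of the Gram determinant. Doing this for $p'=p,\dots,q+1$, we reach a square sub-matrix $H''$ of $H$ with
$$
(\det H'')^2>49^q\Big/\binom pq\ge\Bigl(\frac{49}{4e}\Bigr)^q>4.
$$
Here we have used $\binom pq\le(ep/q)^q\le(4e)^q$. Thus $H''$ is improving.
\end{proof}

\begin{lemma}\label{walk_lm}
Let $M\in\RR^{N\times n}$ and $F\in\RR^{f\times n}$, where $f\ge1$. Let $y\in\RR^n$ have $p_0$ non-integer coordinates, and put $\ell=\lceil\log(8\max\{N,p_0,1\})\rceil$. Then $M$ has an improving sub-matrix, or there is a vector $y'$ with at most $4f$ non-integer coordinates such that
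$$
\lfloor y\rfloor\le y'\le\lceil y\rceil,\qquad Fy'=Fy,\qquad\|M(y'-y)\|_\infty\le35\,\ell.
$$
For rational data, one of these objects can be found in expected polynomial time.
\end{lemma}

The proof of Lemma \ref{walk_lm} is given in the Appendix.

\subsection{The Rounding Theorem}

\begin{lemma}\label{round_lm}
Let $\BC$ be reduced, let $\SC$ and $W$ be given by Lemmas \ref{C_lm} and \ref{W_lm}, and put $\RC=\NC\cup\SC$. Let $x,c\in\RR^n$ and $Wx\in\ZZ^k$. Then $T_{\NC}$ has an improving sub-matrix, or there is $z\in\ZZ^n$ such that
\begin{enumerate}
\item $c^\top z\ge c^\top x$;
\item $\|A(z-x)\|_\infty\le\rho$;
\item $\lfloor A_ix\rfloor\le A_iz\le\lceil A_ix\rceil$, for all $i\notin\RC$.
\end{enumerate}
For rational data, one of these objects can be found in expected polynomial time, once the data of Lemmas \ref{C_lm} and \ref{W_lm} have been computed.
\end{lemma}

\begin{proof}
Put $y^0=A_{\BC}x$ and $\gamma^\top=c^\top A_{\BC}^{-1}$. Let $F$ be the matrix with the $s+1$ rows $C$ and $\gamma^\top$. We modify $y^0$ in four steps.

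\emph{Step 1.} Put $y^1=y^0+t$, where $t$ is given by Lemma \ref{W_lm}. Then $Cy^1\in\Lambda$ and $\gamma^\top y^1\ge\gamma^\top y^0$. Since $\BC$ is reduced, $\|T(y^1-y^0)\|_\infty\le2s^2$.

\emph{Step 2.} Let $y^2$ be a vertex of the polytope
$$
\bigl\{y\colon\lfloor y^1\rfloor\le y\le\lceil y^1\rceil,\ Fy=Fy^1,\ T_{\NC}\,y=T_{\NC}\,y^1\bigr\}.
$$
It has $p_0\le\min\{n,\,m+s+1\}$ non-integer coordinates.

\emph{Step 3.} Apply Lemma \ref{walk_lm} to $y^2$, $F$, and the matrix $M$ formed by the distinct rows of $T_{\NC}$. If an improving sub-matrix is found, we are done. Otherwise, we get a vector $y^3$ with at most $4(s+1)$ non-integer coordinates, such that $Fy^3=Fy^1$, $\lfloor y^1\rfloor\le y^3\le\lceil y^1\rceil$, and
$$
\|T(y^3-y^1)\|_\infty\le35\,\ell.
$$
The last bound also covers the rows in $\BC$, since they change by at most $1$.

\emph{Step 4.} For $j\in\BC\setminus\SC$, put $d_j=e_j-\sum_{i\in\SC}C_{ij}e_i$. Then $Cd_j=0$ and $\|Td_j\|_\infty\le2(s+1)$. For each such $j$, choose $\theta_j$ so that
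$$
y^3_j+\theta_j\in\{\lfloor y^3_j\rfloor,\lceil y^3_j\rceil\}\qquad\text{and}\qquad\theta_j\,\gamma^\top d_j\ge0.
$$
Put $y^4=y^3+\sum_j\theta_jd_j$. At most $4(s+1)$ of the numbers $\theta_j$ are nonzero, so $\|T(y^4-y^3)\|_\infty\le8(s+1)^2$.

The coordinates of $y^4$ outside $\SC$ are integer, and $Cy^4=Cy^1\in\Lambda\subseteq\ZZ^{\SC}$. The matrix $C$ is integer and its columns in $\SC$ form the identity, so the coordinates of $y^4$ in $\SC$ are integer too. By Lemma \ref{C_lm}, $z=A_{\BC}^{-1}y^4\in\ZZ^n$.

No step decreases $\gamma^\top y$, which gives Statement 1. A coordinate $j\in\BC\setminus\SC$ is not changed in Step 1, and afterwards it stays between its floor and its ceiling. This gives Statement 3. Summing the errors, we obtain
$$
\|A(z-x)\|_\infty=\|T(y^4-y^0)\|_\infty\le10(s+1)^2+35\,\ell.
$$
Here $s+1\le\log(2\Delta)$. It remains to estimate $\ell$. If $m\le n$, then $M$ has at most $m$ rows and $p_0\le m+s+1$. If $m>n$, then $p_0\le n$, and $M$ has at most $(n^2+n)\Delta^2+1$ rows by Fact \ref{rows_fact}. In both cases, $\ell=O(\log(\min\{n,m\}+2)+\log(2\Delta))$. So Statement 2 holds for a suitable constant $c_0$ in \eqref{rho_eq}.
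\end{proof}

We can now state the main structural result.

\begin{theorem}\label{round_th}
Let $A\in\ZZ^{(n+m)\times n}$ have rank $n$, and let $\Delta=\Delta(A)$. There are a matrix $W\in\ZZ^{k\times n}$ of rank $k$, with $k\le\log\Delta$ and $k^k\le\Delta^2$, and a set $\RC$ of at most $m+\log\Delta$ rows of $A$, such that the following holds. For every $x\in\RR^n$ with $Wx\in\ZZ^k$ and every $c\in\RR^n$, there is $z\in\ZZ^n$ with
$$
c^\top z\ge c^\top x,\qquad\|A(z-x)\|_\infty\le\rho,\qquad\lfloor A_ix\rfloor\le A_iz\le\lceil A_ix\rceil\quad\text{for }i\notin\RC.
$$
\end{theorem}

\begin{proof}
Apply Lemma \ref{round_lm} to a base with $D=\Delta$. By Remark \ref{swap_rm}, this base is reduced, and the first alternative of the lemma is impossible.
\end{proof}

\begin{remark}\label{k_rm}
The bound $k^k\le\Delta^2$ is optimal up to the constant in the exponent. Let $A$ be $n^3$ times the $n\times n$ identity matrix. Then $\Delta=n^{3n}$, and $\rho=O(n^2\log^2n)$ is less than $n^3/2$ for large $n$. If $W$ has fewer than $n$ rows, then its kernel contains a point $x$ with $\|x\|_\infty=1/2$. Every $z\in\ZZ^n$ has $\|A(z-x)\|_\infty\ge n^3/2>\rho$. Hence $k\ge n$ is necessary, that is, $k^k\ge\Delta^{1/3}$.
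\end{remark}

\section{Algorithms With Polynomial Dependence On $\Delta$}

\subsection{The Problem In The Canonical Form}

\begin{theorem}\label{alg_th}
There is a randomized algorithm for \ref{CF} with expected running time $\poly(\varphi,\Delta)$, which always gives one of the following two answers.
\begin{enumerate}
\item A correct report that \ref{CF} is infeasible.
\item A $\rho$-feasible point $z\in\ZZ^n$, which violates at most $m+\log\Delta$ rows and satisfies $c^\top z\ge c^\top z^*$ for every optimal solution $z^*$ of \ref{CF}.
\end{enumerate}
The value of $\Delta$ need not be known.
\end{theorem}

\begin{proof}
By \cite[Section 17.1]{Schrijver}, we can compute a number $L=2^{\poly(\varphi)}$ such that the box $\|x\|_\infty\le L$ contains a feasible integer point if one exists, and an optimal one if one exists. Start with any base, and repeat the following steps.

\emph{Step 1.} Make the base reduced, using Remark \ref{swap_rm}. Compute $\SC$ and $W$ by Lemmas \ref{C_lm} and \ref{W_lm}.

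\emph{Step 2.} For an integer $v$, consider the polytope
$$
\KC_v=\bigl\{Wx\colon b_l\le Ax\le b_r,\ \|x\|_\infty\le L,\ c^\top x\ge v\bigr\}\subseteq\RR^k.
$$
Linear programming tests whether it is empty and provides a strong separation oracle for it. By Fact \ref{IP_fact} and binary search, find the largest $v\in[-L\|c\|_1,\,L\|c\|_1]$ with $\KC_v\cap\ZZ^k\ne\emptyset$. If there is no such $v$, report infeasibility. Otherwise, use linear programming to find a point $x$ with $b_l\le Ax\le b_r$, $c^\top x\ge v$, and $Wx\in\ZZ^k$. For $k=0$, the whole step is linear programming.

\emph{Step 3.} Apply Lemma \ref{round_lm} to $x$ and $c$. If it gives a point $z$, return $z$. If it gives an improving sub-matrix, change the base according to \eqref{swap_eq}, and go to Step 1.

We check correctness. Since $W$ is integer, every feasible integer point $z'$ in the box satisfies $Wz'\in\KC_{c^\top z'}\cap\ZZ^k$. So a report of infeasibility is correct, and $v\ge c^\top z^*$ for every optimal solution $z^*$. By Lemma \ref{round_lm}, the returned point is $\rho$-feasible and $c^\top z\ge v$. The bounds $b_l$ and $b_r$ are integer, so Statement 3 of that lemma shows that only rows in $\RC$ can be violated.

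By Remark \ref{swap_rm}, there are at most $1+\log\Delta$ iterations. Step 1 takes time $\poly(\varphi,\Delta)$. Step 2 takes expected time $k^{O(k)}\poly(\varphi)$, which is $\poly(\varphi,\Delta)$ because $k^k\le\Delta^2$. Step 3 takes expected polynomial time.
\end{proof}

\begin{remark}\label{hard_rm}
Both relaxations in Theorem \ref{alg_th} are needed, unless NP-hard problems can be solved in randomized polynomial time.

\emph{The violation cannot be zero.} A graph has a clique of size $q$ if and only if the system
$$
y_{uv}\le x_u,\quad y_{uv}\le x_v\quad\text{for all edges }uv,\qquad\sum_vx_v\le q,\qquad\sum_{uv}y_{uv}\ge\binom q2
$$
has a $0/1$ solution. Its matrix is totally unimodular apart from the last two rows. Expanding along these rows gives $\Delta\le n^2$, where $n$ is the number of variables.

\emph{The running time cannot be polynomial in $\varphi$ alone.} Take a set partitioning system $Hx=\one$, $0\le x\le\one$, with a $0/1$ matrix $H$, and multiply all its constraints by $n^3$. By Hadamard's inequality, $\log\Delta=O(n\log n)$, so $\rho<n^3$ for large $n$. Then every $\rho$-feasible point is feasible.
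\end{remark}

\subsection{Consequences For Other Problems}\label{cor_subs}

\begin{corollary}
Let $A\in\ZZ^{m\times n}$ have rank $m$, and let its $m\times m$ minors be at most $\Delta$ in absolute value. Consider the problem
$$
\max\{c^\top x\colon Ax=b,\ 0\le x\le u,\ x\in\ZZ^n\}
$$
with integer data. In expected time $\poly(\varphi,\Delta)$, one can prove that it is infeasible, or find $z\in\ZZ^n$ such that $Az=b$, $-\rho\one\le z\le u+\rho\one$, and $c^\top z$ is at least the value of every optimal solution. At most $m+\log\Delta$ coordinates of $z$ lie outside their ranges.
\end{corollary}

\begin{proof}
If $Ax=b$ has no integer solution, or if $n=m$, the claim is trivial. Otherwise, the integer solutions are $x^0+\hat A\hat x$ with $\hat x\in\ZZ^{n-m}$, where the columns of $\hat A$ form a basis of $\ker A\cap\ZZ^n$. The maximal minors of $\hat A$ equal, up to sign, the complementary minors of $A$ divided by their greatest common divisor, see \cite{GSMP}. So $\Delta(\hat A)\le\Delta$. Apply Theorem \ref{alg_th} to the system $-x^0\le\hat A\hat x\le u-x^0$.
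\end{proof}

\begin{corollary}
Let $A\in\ZZ^{(n+m)\times n}$ have rank $n$, and let $w\in\ZZ^{n+m}$. In expected time $\poly(\varphi,\Delta)$, one can find $z\in\ZZ^n$ with
$$
\|Az-w\|_\infty\le\min_{x\in\ZZ^n}\|Ax-w\|_\infty+\rho.
$$
\end{corollary}

\begin{proof}
Run the algorithm on the systems $w-t\one\le Ax\le w+t\one$. The value $t=-1$ is infeasible, and for $t=\|w\|_\infty$ a point is returned. Bisection finds an integer $t$ such that $t-1$ is infeasible and a point $z$ is returned for $t$. Then the minimum is at least $t$, while $\|Az-w\|_\infty\le t+\rho$.
\end{proof}

The next statement gives exact answers. It complements the average-case results of \cite{GSMP,PSW}, since it holds near every right-hand side. Here we assume that $\Delta$, or an upper bound on it, is given, so that $\rho$ is known.

\begin{corollary}
There is an algorithm with expected running time $\poly(\varphi,\Delta)$ that, given $A$, $b$, and $t\in\ZZ$, either correctly decides whether $Ax\le b+t\one$ has an integer solution or gives no answer. For fixed $A$ and $b$, the second outcome can occur for at most $2\rho$ values of $t$.
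\end{corollary}

\begin{proof}
Run the algorithm of Theorem \ref{alg_th} with the right-hand sides $b+(t-\rho)\one$ and $b+t\one$. A point returned by the first run solves the given system. A report of infeasibility by the second run also settles the question. If neither occurs, then the system is infeasible for $t-\rho$ and feasible for $t+\rho$. Feasibility is monotone in $t$, so at most $2\rho$ integers $t$ have this property.
\end{proof}

\section{The Width Of Lattice-Free Polyhedra And The Case $m=1$}

\begin{theorem}\label{flat_th}
Let $A$, $b_l$, and $b_r$ be as in \ref{CF}. Assume that $\PC=\{x\in\RR^n\colon b_l\le Ax\le b_r\}$ is nonempty and lattice-free. Then the following statements hold.
\begin{enumerate}
\item $\width(\PC)=O\bigl((m+\log(2\Delta))\cdot\rho\bigr)$.
\item The polyhedron $\{x\colon b_l+\rho\one\le Ax\le b_r-\rho\one\}$ is empty or has lattice width
$$
O\bigl(\log(2\Delta)\cdot(\log\log(4\Delta))^2\bigr).
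$$
\end{enumerate}
\end{theorem}

\begin{proof}
Take $W$ and $\RC$ from Theorem \ref{round_th}, and remove from $\RC$ the zero rows of $A$. Call a point $x\in\PC$ \emph{deep} if $(b_l)_i+\rho\le A_ix\le(b_r)_i-\rho$ for all $i\in\RC$.

No deep point $x$ has $Wx\in\ZZ^k$. Indeed, the point $z$ from Theorem \ref{round_th} would satisfy the constraints in $\RC$ because $x$ is deep. It would satisfy the other constraints because their bounds are integer. So $z$ would lie in $\PC$.

Let $\PC'$ be any nonempty rational polyhedron that consists of deep points. Then $k\ge1$, and $W\PC'$ is lattice-free in $\RR^k$. By Fact \ref{flat_fact}, $W\PC'$ has width $O(k\log^3(2k))$ in some direction $u\in\ZZ^k\setminus\{0\}$. The vector $W^\top u$ is integer, and it is nonzero because $W$ has rank $k$. Since $k\le\log\Delta$ and $k\log k\le2\log\Delta$, we obtain
\begin{equation}\label{deep_eq}
\width(\PC')=O(k\log^3(2k))=O\bigl(\log(2\Delta)\cdot(\log\log(4\Delta))^2\bigr).
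\end{equation}
This proves Statement 2.

For Statement 1, note that the right-hand side of \eqref{deep_eq} is $O(\rho)$. Put $r=|\RC|\le m+\log\Delta$. If $r=0$, take $\PC'=\PC$. If $\PC$ has width at most $4r\rho$ in the direction of some row from $\RC$, we are done as well.

In the remaining case, for each $i\in\RC$ there are two rational points of $\PC$ whose values of $A_ix$ differ by at least $4r\rho$. Their midpoint $x^i$ has slack at least $2r\rho$ in both constraints of the row $i$. Hence the point $\bar x=\frac1r\sum_{i\in\RC}x^i$ has slack at least $2\rho$ in all constraints of all rows from $\RC$. So every point of $\PC'=\frac12\bar x+\frac12\PC$ is deep. By \eqref{deep_eq}, $\width(\PC)=2\width(\PC')=O(\rho)$.
\end{proof}

\begin{corollary}\label{simplex_cor}
Let $A\in\ZZ^{(n+1)\times n}$ and $b\in\ZZ^{n+1}$. If $\{x\colon Ax\le b\}$ is a lattice-free simplex, then its lattice width is $O(\log^3(2\Delta))$. For infinitely many $\Delta$, there are such simplices of lattice width $\frac12\log\Delta-1$.
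\end{corollary}

\begin{proof}
The upper bound is Theorem \ref{flat_th} with $m=1$. For the lower bound, let $n\ge3$, and consider the system
$$
2x_i\ge1\quad\text{for }i=1,\dots,n,\qquad x_1+\dots+x_n\le n-1.
$$
It has $\Delta=2^n$. An integer solution would have all $x_i\ge1$, so there is none. The simplex is a translate of the standard simplex dilated by $n/2-1$, so its lattice width is $n/2-1$.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{walk_lm}]
After subtracting $\lfloor y\rfloor$, we may assume that $y\in[0,1)^n$. We may also assume that $p_0>4f$, so that $p_0\ge5$. Put $\delta=1/p_0$, and denote the initial point by $y^0$.

\emph{The walk.} Let $y$ be the current point, $\JC$ be the set of its non-integer coordinates, and $p=|\JC|$. If $p\le4f$, we stop. Otherwise, apply Lemma \ref{sub_lm} to the columns of $M$ in $\JC$. If an improving sub-matrix is found, we stop. If not, intersect the obtained subspace with $\ker F$. This gives a subspace $U$ of vectors supported on $\JC$ such that
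$$
U\subseteq\ker F,\qquad\dim U\ge p/2,\qquad\|\Pi_Ua\|_2\le7\quad\text{for all rows }a\text{ of }M.
$$
Draw $\xi\in\{-1,1\}^{\JC}$ uniformly, and put $v=\Pi_U\xi$. Let $t$ be the largest number in $[0,\delta]$ such that both $y+tv$ and $y-tv$ lie in $[0,1]^n$. Replace $y$ by $y+tv$.

The walk preserves $Fy$ and stays in $[0,1]^n$. It never changes an integer coordinate. The number $t$ is the same for $\xi$ and $-\xi$. So, given the past and the pair $\{\xi,-\xi\}$, the step has a uniformly random sign.

\emph{The number of steps.} Call a step \emph{short} if $t<\delta$. In a short step, at least one of the two signs makes a new coordinate integer. Hence a short step decreases $p$ with conditional probability at least $1/2$.

Split the walk into phases. The phase $P\in\{p_0,p_0/2,p_0/4,\dots\}$ consists of the steps with $P/2<p\le P$. There are at most $\ell$ phases, and the expected number of short steps in the phase $P$ is at most $2P$.

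Consider $\Phi(y)=\sum_jy_j(1-y_j)\ge0$. At the start of the phase $P$, we have $\Phi\le P/4$. By the symmetry of the sign, one step decreases $\Phi$ in conditional expectation by $\EE\,t^2\|v\|_2^2$. We have $\EE\|v\|_2^2=\dim U\ge P/4$, and always $\|v\|_2^2\le P$. Therefore,
$$
\EE\,t^2\|v\|_2^2\ge\delta^2\Bigl(\frac P4-P\cdot\Pr[\text{the step is short}]\Bigr).
$$
Let $\tau_P$ be the number of steps in the phase $P$. We sum this inequality over the phase, truncated at any finite time, and pass to the limit. This gives
$$
\delta^2\,\frac P4\,\EE\tau_P\le\frac P4+2\delta^2P^2,\qquad\text{so}\qquad\delta^2\,\EE\tau_P\le1+\frac8{p_0}<3.
$$
By Markov's inequality, the walk stops within $K=12\,\ell/\delta^2$ steps with probability at least $3/4$.

\emph{The error.} Let $y^K$ be the point after $K$ steps, where the point does not move once the walk has stopped. Fix a row $a$ of $M$ and $\lambda\in\RR$. Conditionally on the past, one step satisfies
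$$
\EE\,e^{\lambda ta^\top v}=\EE\cosh(\lambda t\,a^\top v)\le\EE\cosh\bigl(\lambda\delta\,(\Pi_Ua)^\top\xi\bigr)\le e^{49\lambda^2\delta^2/2}.
$$
Hence $\EE\exp\bigl(\lambda\,a^\top(y^K-y^0)\bigr)\le\exp(294\,\ell\lambda^2)$, and the Chernoff bound gives
$$
\Pr\bigl[\,|a^\top(y^K-y^0)|>35\,\ell\,\bigr]\le2\exp\Bigl(-\frac{(35\,\ell)^2}{1176\,\ell}\Bigr)\le2e^{-\ell}\le\frac1{4N}.
$$
We take the union bound over the $N$ rows. With probability at least $1/2$, the walk stops within $K$ steps, and it has found either an improving sub-matrix or a point with all the required properties. This proves existence.

\emph{The running time.} For rational data, the outcome can be checked, and we restart after a failure. The expected number of runs is at most $2$, and each run has at most $K=12\,\ell p_0^2$ steps. The subspace $U$ depends only on $\JC$, $M$, and $F$, so every $v$ has polynomial encoding length. The number $t$ equals $\delta$, $y_j/|v_j|$, or $(1-y_j)/|v_j|$ for some $j$. Thus each step multiplies a common denominator of $y$ by an integer of polynomial length, and all numbers remain of polynomial size.
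\end{proof}

\end{document}
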